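\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title[Removing Killing initial data]{Removing Killing initial data by vacuum deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that generic solutions of the vacuum constraint equations on a
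closed manifold have no Killing initial data (KIDs), global or local.
This holds in every dimension \(n\ge3\), for every cosmological constant,
and with no condition on the mean curvature.
On a bounded domain, all KIDs can be removed by an arbitrarily small vacuum
deformation supported in that domain, provided that none of them is future causal.
It follows that generic spatially closed vacuum spacetimes have no local
Killing fields, and that connected sums of closed vacuum data sets can be
formed without a nondegeneracy hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

We study the genericity problem for Killing initial data considered by Beig, Chru\'sciel and Schoen \cite{BCS}, on closed manifolds of dimension \(n\ge3\).

Killing initial data are the elements of the cokernel of the linearized constraint operator.
Moncrief \cite{Moncrief} identified them with the Killing fields of the vacuum development.
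On a closed manifold they cause linearization instability; see Brill and Deser \cite{BrillDeser}, and see \cite{FMM,AMM} for the resulting conical singularities of the space of solutions.
Their absence is a hypothesis in the local deformation theorems of Corvino \cite{Corvino}, Corvino and Schoen \cite{CS} and Chru\'sciel and Delay \cite{CD}.
It is also assumed in the gluing theorems of Chru\'sciel, Isenberg and Pollack \cite{CIP} and Hintz \cite{Hintz}.

This hypothesis is expected to hold generically.
Beig, Chru\'sciel and Schoen \cite{BCS} confirmed the expectation for asymptotically flat data, for asymptotically hyperbolic data of constant mean curvature, and for a class of data on closed manifolds with mean curvature close to a constant.
They also showed that local symmetries are generically absent near data with no global ones.
The restriction on the mean curvature comes from the conformal method.
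As far as we know, the case of general data on a closed manifold has remained open.

Fix \(\Lambda\in\R\).
For a pair \(z=(g,K)\) consisting of a Riemannian metric and a symmetric two-tensor on an \(n\)-manifold \(M\), put \(\tau=\tr_gK\) and
\begin{equation}\label{eq:constraints}
\Phi(z)=\bigl(R_g+\tau^2-|K|^2-2\Lambda,\ 2(\dv K-d\tau)\bigr).
\end{equation}
We call \(z\) \emph{vacuum} if \(\Phi(z)=0\).
Data are smooth unless stated otherwise.
A pair \(\xi=(N,Y)\), consisting of a function and a vector field, acts on a function and a one-form by \(\langle\xi,(f,\alpha)\rangle=Nf+\alpha(Y)\).
Suppose \(z\) is induced on a hypersurface of a spacetime \((\mathcal M,\gamma)\), with future unit normal \(\nu\) and \(K=\nabla\nu\).
The Gauss and Codazzi equations then read
\begin{equation}\label{eq:gauss}
\langle\xi,\Phi(z)\rangle=2G(\nu,N\nu+Y),\qquad
G=\Ric_\gamma-\tfrac12R_\gamma\gamma+\Lambda\gamma .
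\end{equation}

Let \(P=D\Phi(z)\), and let \(P^*\) be its formal adjoint with respect to \(dV_g\).
A \emph{KID} on an open set \(U\) is a solution of \(P^*\xi=0\) on \(U\), and \(\cK(U)\) is the space of these solutions.
A KID is \emph{future causal} if \(N\ge|Y|\) at every point of \(U\).
We say that \(z\) has \emph{no KIDs} on \(U\) if \(\cK(U)=0\), and \emph{no local KIDs} in \(U\) if \(\cK(U')=0\) for every open \(U'\subset U\).
A \emph{domain} is a connected, relatively compact open set with smooth boundary.
The boundary may be empty, so a closed connected manifold is a domain.

For closed manifolds the expectation takes the following form.

\begin{conjecture}[cf.\ \cite{BCS}]\label{conj}
On a closed connected manifold, vacuum data without KIDs are dense among all vacuum data, and generic vacuum data have no local KIDs.
\end{conjecture}

We prove Conjecture~\ref{conj} without further assumptions.

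\begin{theorem}\label{thm:closed}
Let \(M\) be a closed connected manifold of dimension \(n\ge3\), and let \(\Lambda\in\R\).
Give the set \(\cV(M)\) of vacuum data on \(M\) the \(C^\infty\) topology.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item The data with no KIDs on \(M\) form an open dense subset of \(\cV(M)\).
\item The data with no local KIDs in \(M\) form a dense \(G_\delta\) subset of \(\cV(M)\).
\end{enumerate}
\end{theorem}

The same argument has a localized version, in which only future causal KIDs matter.

\begin{theorem}\label{thm:local}
Let \(z_0\) be vacuum data on a manifold of dimension \(n\ge3\), and let \(\Omega\) be a domain on which \(z_0\) has no nonzero future causal KID.
Then every \(C^\infty\) neighborhood of \(z_0\) contains vacuum data that equal \(z_0\) outside \(\Omega\) and have no local KIDs in \(\Omega\).
\end{theorem}

For example, Theorem~\ref{thm:local} applies to every domain of a Schwarzschild slice that meets the black hole interior, where all Killing fields are spacelike or zero.
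The hypothesis cannot be omitted.
Indeed, vacuum data on \(\R^n\) with \(\Lambda=0\) that equal \((\delta,0)\) outside a ball come from Minkowski space, by the equality case of the positive mass theorem \cite{CM}.
We do not claim that every future causal KID is an obstruction.

The plan of the proof comes from the work of Tan and Zhang \cite{TZ} on scalar curvature deformations of isoparametric tubes in the round sphere.
There the obstruction is formed by the height functions.
Their Theorem~1.1 cancels it by adjusting finitely many compactly supported parameters.
Their Proposition~4.3 first passes to a nearby metric with the same scalar curvature and no static potential, and only then applies Corvino's theorem.
These steps rely on a radial differential equation and on an irreducible group of symmetries.
We carry them out for arbitrary vacuum data, taking the amplitudes of high-frequency waves as parameters.
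The tubes of \cite{TZ} with at least two principal curvatures, with \(K=0\), satisfy the hypothesis of Theorem~\ref{thm:local}, because each height function has mean zero on them.

Several other ingredients have precedents.
The quadratic obstruction that we cancel is the one studied in \cite{BrillDeser,FMM,AMM}.
The effective energy of high-frequency waves goes back to Isaacson \cite{Isaacson} and Choquet-Bruhat \cite{CB}, and Friedman \cite{Friedman} exploited its sign where a Killing field is spacelike.
Czimek and Rodnianski \cite{CR} and Mao, Oh and Tao \cite{MOT} used nonlinear terms to overcome the linear obstructions to gluing near Minkowski space.
The use of Bogovski\u{\i} operators for the constraints is taken from \cite{MOT}.
Causal Killing fields also appear in Huang and Lee's study of the improvability of the dominant energy condition \cite{HL}.

Theorems~\ref{thm:closed} and~\ref{thm:local} have three consequences.
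Generic spatially closed vacuum spacetimes carry no Killing field on any open set (Corollary~\ref{cor:spacetime}).
The constraint map of a closed manifold is open at every vacuum data set, including the linearization unstable ones (Corollary~\ref{cor:open}).
Finally, the gluing theorem of \cite{CIP} holds when only future causal KIDs are excluded, and holds unconditionally for closed manifolds (Corollary~\ref{cor:glue}).

Section~\ref{sec:linear} contains the linear theory.
Section~\ref{sec:removal} proves Theorem~\ref{thm:local}, and Section~\ref{sec:closed} proves Theorem~\ref{thm:closed}.
Section~\ref{sec:applications} derives the three corollaries.

\section{The linearized constraints on a domain}\label{sec:linear}

Fix vacuum data \(z_0=(g,K)\) and a domain \(\Omega\).
Operators and norms refer to \(z_0\), and \(\cK=\cK(\Omega)\).
We write \(*\) for contractions with coefficients depending only on \(g\).
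For \(v=(h,k)\),
\begin{equation}\label{eq:P}
\begin{aligned}
Pv=\bigl(&\dv\dv h-\Delta\tr h+\Ric*h+K*k+K*K*h,\\
&2(\dv k-d\tr k)+K*\nabla h+\nabla K*h\bigr).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:kid}
Every distributional KID on \(\Omega\) is smooth on \(\overline\Omega\) and is determined by its one-jet at any point.
In particular, \(\dim\cK<\infty\).
Suppose \(z_j\to z_0\) in \(C^2(\overline\Omega)\) and \(\xi_j\) is a nonzero KID of \(z_j\) on \(\Omega\).
Then, after rescaling, a subsequence of \(\xi_j\) converges in \(C^1(\overline\Omega)\) to a nonzero element of \(\cK\).
\end{lemma}

\begin{proof}
After the traces are eliminated, the equation \(P^*\xi=0\) becomes
\[
\mathcal L_Yg=-2NK,\qquad
\nabla^2N=N(\Ric*g+K*K)+K*\nabla Y+\nabla K*Y .
\]
Differentiating the first equation and permuting indices gives \(\nabla^2Y=\mathrm{Rm}*Y+\nabla(NK)*g\).
Thus \(\nabla^2\xi\) is a linear function of \((\xi,\nabla\xi)\), with coefficients controlled by the \(C^2\) norm of the data.
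This gives interior smoothness.
Along any curve it is a linear ordinary differential equation for the one-jet.
Uniqueness follows, and integration along the normals to \(\partial\Omega\) gives smoothness up to the boundary.

For the last assertion, normalize the one-jet of \(\xi_j\) at a fixed point to have length one.
Gronwall's inequality bounds \(\xi_j\) in \(C^2(\overline\Omega)\).
A subsequence converges in \(C^1\), and the limit is a nonzero weak solution of \(P^*\xi=0\).
\end{proof}

Only a neighborhood of \(\overline\Omega\) is involved below.
We may therefore regard \(\overline\Omega\) as a subset of a closed manifold, to which \(z_0\) is extended smoothly.
For \(s\in\mathbb Z\), define
\[
\begin{aligned}
X^s&=\{(h,k)\in H^{s+2}\times H^{s+1}:\operatorname{supp}(h,k)\subset\overline\Omega\},\\
E^s&=\{(f,\alpha)\in H^s\times H^s:\operatorname{supp}(f,\alpha)\subset\overline\Omega\}.
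\end{aligned}
\]
Smooth sections with compact support in \(\Omega\) are dense in both spaces.
Let \(E^s_\perp\subset E^s\) be the annihilator of \(\cK\), so that \(PX^s\subset E^s_\perp\).
For \(s>n/2\), the map \(v\mapsto\Phi(z_0+v)\), extended by zero outside \(\overline\Omega\), is smooth from a neighborhood of \(0\) in \(X^s\) to \(E^s\).

We use the Bogovski\u{\i} operators in the form given by Costabel and McIntosh \cite{CMc}.
Let \(U\subset\R^n\) be a bounded open set that is star-shaped with respect to a ball, and let \(\vartheta\) be a smooth function of integral one supported in that ball.
There are pseudodifferential operators \(B^1,\dots,B^n\) of order \(-1\) such that
\[
\partial_jB^jf=f-\vartheta\int f
\]
for compactly supported \(f\).
The support of \(B^jf\) lies in the union of the segments joining \(\operatorname{supp}f\) to \(\operatorname{supp}\vartheta\).
In particular, it lies in \(\overline U\) if \(\operatorname{supp}f\) does.

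\begin{lemma}\label{lem:inverse}
There is a linear operator \(S\), bounded from \(E^s_\perp\) to \(X^s\) for every \(s\), with \(PS=I\).
Moreover, there is a pseudodifferential operator \(S_0\colon E^s\to X^s\), whose two components have orders \(-2\) and \(-1\), such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item \(PS_0-I\) maps \(E^s\) boundedly to \(E^{s+1}\);
\item every element of \(SE^s_\perp\) is the sum of an element of \(S_0E^s\) and a smooth pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(\pi=(h-(\tr h)g)^\sharp\) and \(\varpi=2(k-(\tr k)g)^\sharp\).
These substitutions are invertible.
By \eqref{eq:P}, in a chart we have \(Pv=(\partial_i\partial_j\pi^{ij},\,g_{li}\partial_j\varpi^{ij})\), up to an operator that maps \(X^s\) to \(E^{s+1}\).

Cover \(\overline\Omega\) by finitely many charts in which \(\Omega\) is a ball or a half-ball.
Given \((f,\alpha)\) compactly supported in one chart, set \(A^{ij}=B^j\alpha^i\), \(a^{ij}=\frac12(A^{ij}-A^{ji})\), and
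\[
\pi^{ij}=\tfrac12(B^iB^j+B^jB^i)f,\qquad
\varpi^{ij}=\tfrac12(A^{ij}+A^{ji})+\partial_l\bigl(B^ja^{il}+B^ia^{jl}\bigr).
\]
Both tensors are symmetric, and \(\partial_j\partial_lB^ia^{jl}=0\) by antisymmetry.
Hence, modulo smooth terms supported in \(\Omega\),
\[
\partial_i\partial_j\pi^{ij}=f,\qquad
\partial_j\varpi^{ij}=\tfrac12\partial_j(A^{ij}+A^{ji})+\partial_la^{il}=\alpha^i .
\]
Summing these operators with a partition of unity defines \(S_0\) and proves (i).

By (i), \(PS_0\) is the identity plus a compact operator.
Thus \(PX^0\) is closed in \(E^0\).
Its annihilator is \(\cK\) by Lemma~\ref{lem:kid}, so \(PX^0=E^0_\perp\).
The restriction of \(PS_0\) to \(E^0_\perp\) has index zero, and its kernel has a basis \(u_1,\dots,u_m\) of smooth sections.
By density, there are \(w_1,\dots,w_m\in C_c^\infty(\Omega)\) such that the \(Pw_i\) span a complement of its range in \(E^0_\perp\).
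Define
\[
S_1u=S_0u+\sum_{i=1}^m(u,u_i)_{L^2}\,w_i .
\]
Then \(PS_1\) is injective on \(E^0_\perp\).
For every \(s\), the operator \(PS_1-I\) gains one derivative, so the kernel of \(PS_1\) in \(E^s_\perp\) consists of smooth sections and is trivial.
Hence \(PS_1\) is invertible on every \(E^s_\perp\), and we take \(S=S_1(PS_1)^{-1}\).
\end{proof}

The next lemma lets us solve nonlinear problems in a single Sobolev space and still obtain smooth solutions.

\begin{lemma}\label{lem:regularity}
Let \(s>n/2\), and let \(z=z_0+w+Su\), where \(w\) is smooth and supported in \(\overline\Omega\), and \(u\in E^s_\perp\).
If \(\Phi(z)\) is smooth and the metric of \(z\) is sufficiently close to \(g\) in \(C^1\), then \(z\) is smooth.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inverse}(ii), \(z=(g',K')\) is the sum of a smooth pair and \(S_0u'\) with \(u'\in E^s\).
The constraint map is quasilinear:
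\[
\Phi(z)=\mathcal A(g')(\nabla^2g',\nabla K')+\mathcal B(g',\nabla g',K'),
\]
and the last term lies in \(H^{s+1}\).
Put \(b=\mathcal A(g')-\mathcal A(g)\in H^{s+2}\), and let \(T=(\nabla^2,\nabla)S_0\), an operator of order zero.
Lemma~\ref{lem:inverse}(i) gives
\[
(I+bT)u'\in H^{s+1}.
\]
Since \(b\) is small in \(C^1\), a Neumann series inverts \(I+bT\) on both \(L^2\) and \(H^1\).

Let \(\mathcal D\) be a composition of \(s\) covariant derivatives along smooth vector fields.
The commutator \([T,\mathcal D]\) has order \(s-1\).
Also \([b,\mathcal D]Tu'\in H^1\), because \(\nabla b\) and \(Tu'\) lie in the algebra \(H^s\).
Thus \((I+bT)\mathcal Du'\in H^1\), and so \(\mathcal Du'\in H^1\).
This proves \(u'\in E^{s+1}\).
The smallness required of \(b\) does not depend on \(s\), so the argument can be repeated indefinitely.
\end{proof}

\section{Localized removal of KIDs}\label{sec:removal}

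We now prove Theorem~\ref{thm:local}.
Let \(\cV(\Omega)\) be the set of vacuum data that equal \(z_0\) outside \(\Omega\).
It is a closed subset of an open subset of an affine Fr\'echet space, and hence a Baire space.
Let \(\cN(\Omega)\) be the space of smooth solutions of \(Pv=0\) supported in \(\overline\Omega\).
For smooth \(v,w\) supported in \(\overline\Omega\), define \(Q(v,w)\in\cK^*\) by
\begin{equation}\label{eq:Q}
Q(v,w)(\xi)=\frac12\int_\Omega\bigl\langle\xi,D^2\Phi(z_0)(v,w)\bigr\rangle\,dV_g .
\end{equation}
One integration by parts in the terms of type \(h*\nabla^2h\) and \(h*\nabla k\) shows that \(Q\) is bounded for the norm of \(X^{-1}\subset H^1\times L^2\).

Let \(\phi\) be a function without critical points on a small coordinate ball in \(\Omega\), and put \(\omega=d\phi/|d\phi|\).
Let \(a\) be a smooth function with compact support in that ball.
Define \(e_{a,\phi}\in\cK^*\) by
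\[
e_{a,\phi}(N,Y)=\int_\Omega a^2\bigl(N+\omega(Y)\bigr)\,dV_g,
\]
and let \(\cE\) be the set of all such functionals.
It is invariant under multiplication by positive numbers.
We can concentrate \(a^2\) at any point, and \(\omega\) can be any unit covector there.
Hence
\begin{equation}\label{eq:dual-cone}
e(\xi)\ge0\ \text{ for all }e\in\cE
\quad\Longleftrightarrow\quad
\xi\text{ is future causal}.
\end{equation}
Applying this to \(\pm\xi\) shows that \(\cE\) spans \(\cK^*\).

\begin{lemma}\label{lem:waves}
For every \(e\in\cE\) there are \(v_\lambda\in\cN(\Omega)\) such that, as \(\lambda\to\infty\),
\[
Q(v_\lambda,v_\lambda)\to-e,\qquad
Q(v_\lambda,w)\to0\quad\text{for each fixed }w\in\cN(\Omega).
\]
\end{lemma}

\begin{proof}
Write \(e=e_{a,\phi}\).
Since \(n\ge3\), there is a smooth symmetric tensor \(A\) on the coordinate ball with \(\tr A=0\), \(A(\nabla\phi,\cdot)=0\) and \(|A|=1\).
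Set \(\tilde v_\lambda=(h,k)\), where
\begin{equation}\label{eq:wave}
h=\frac{2a}{\lambda|d\phi|}\sin(\lambda\phi)\,A,\qquad
k=a\cos(\lambda\phi)\,A .
\end{equation}
These pairs are bounded in \(X^{-1}\) and converge weakly to zero.
Both tensors are trace-free, and the phase is not differentiated in \(\dv h\) or \(\dv k\).
Therefore \eqref{eq:P} gives
\[
P\tilde v_\lambda=F_1\cos(\lambda\phi)+\lambda^{-1}F_2\sin(\lambda\phi),
\]
with \(F_1,F_2\) smooth, compactly supported and independent of \(\lambda\).
Hence \(\|P\tilde v_\lambda\|_{E^{-1}}=O(\lambda^{-1})\).
By Lemma~\ref{lem:inverse},
\[
v_\lambda=\tilde v_\lambda-SP\tilde v_\lambda\in\cN(\Omega),\qquad
\|v_\lambda-\tilde v_\lambda\|_{X^{-1}}=O(\lambda^{-1}).
\]
This proves the second limit, and reduces the first to a computation for \(\tilde v_\lambda\).

The terms of \(D^2\Phi(z_0)(\tilde v_\lambda,\tilde v_\lambda)\) that are not \(O(\lambda^{-1})\) have the forms
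\[
h*\nabla^2h,\quad\nabla h*\nabla h,\quad k*k,\quad h*\nabla k,\quad\nabla h*k,
\]
with all derivatives falling on the phase.
At a given point they agree with the corresponding terms for a plane wave on flat data.
So consider the metric \(dr^2+\delta+h(r)\) on \(\R\times\R^{n-1}\) together with the tensor \(k(r)\), where \(h\) and \(k\) are tangential and trace-free for \(\delta\).
Let \(W=\frac12(\delta+h)^{-1}h'\).
The scalar curvature is \(-2(\tr W)'-(\tr W)^2-\tr W^2\), and the second component of \eqref{eq:constraints} is \(-2(\langle W,k\rangle+\tau')\,dr\).
To second order, \(\tr W=-\frac12\langle h,h'\rangle\) and \(\tau=-\langle h,k\rangle\).
The quadratic part of \(\Phi\) is thus
\[
\Bigl(\langle h,h'\rangle'-\tfrac14|h'|^2-|k|^2,\ \bigl(2\langle h,k\rangle'-\langle h',k\rangle\bigr)\,dr\Bigr).
\]
Inserting \eqref{eq:wave}, we obtain
\[
\tfrac12D^2\Phi(z_0)(\tilde v_\lambda,\tilde v_\lambda)
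=a^2\bigl(3\cos(2\lambda\phi)-1\bigr)\,(1,\omega)+O(\lambda^{-1}).
\]
The first limit follows from the Riemann--Lebesgue lemma.
\end{proof}

Call \(v\in\cN(\Omega)\) \emph{regular} if \(w\mapsto Q(v,w)\) maps \(\cN(\Omega)\) onto \(\cK^*\).
When \(\cK=0\), every \(v\) is regular.

\begin{lemma}\label{lem:regular-zero}
The space \(\cN(\Omega)\) contains a regular element.
Suppose in addition that some \(v_0\in\cN(\Omega)\) satisfies
\begin{equation}\label{eq:hypothesis}
Q(v_0,v_0)(\xi)>0\quad\text{for every nonzero future causal }\xi\in\cK .
\end{equation}
Then there is a regular \(v\) with \(Q(v,v)=0\).
\end{lemma}

\begin{proof}
Assume \(\cK\ne0\).
Let \(v_0\in\cN(\Omega)\) be arbitrary for the moment, put \(q=Q(v_0,v_0)\), and let \(e_1,\dots,e_m\in\cE\) span \(\cK^*\).
Given \(\delta>0\), use Lemma~\ref{lem:waves} to choose \(v_1,\dots,v_m\) one after another so that
\[
|Q(v_j,v_j)+e_j|<\delta,\qquad |Q(v_i,v_j)|<\delta\quad(0\le i<j\le m).
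\]
For \(b\in\R^m\), put \(v(b)=v_0+\sum_jb_jv_j\) and \(F(b)=Q(v(b),v(b))\).
Near \(\mathbf1=(1,\dots,1)\), the map \(F\) is \(O(\delta)\)-close in \(C^1\) to
\[
F_0(b)=q-\sum_{j=1}^mb_j^2e_j ,
\]
which is a submersion at \(\mathbf1\).
Since \(\partial_jF=2Q(v(b),v_j)\), the element \(v(b)\) is regular when \(b\) is near \(\mathbf1\) and \(\delta\) is small.
This proves the first assertion.

Now assume \eqref{eq:hypothesis}.
Let \(\mathcal C\) be the convex cone generated by \(\cE\); it has nonempty interior.
If \(q\) were not an interior point, there would be \(\xi\ne0\) with \(q(\xi)\le0\le e(\xi)\) for all \(e\in\cE\).
This contradicts \eqref{eq:dual-cone} and \eqref{eq:hypothesis}.
So \(q\) remains in \(\mathcal C\) after we subtract a small positive multiple of the sum of a basis taken from \(\cE\).
We can therefore choose the spanning family above with \(q=e_1+\dots+e_m\).
Then \(F_0(\mathbf1)=0\).
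For small \(\delta\), the inverse function theorem gives a zero \(b\) of \(F\) near \(\mathbf1\), and we take \(v=v(b)\).
\end{proof}

\begin{lemma}\label{lem:curve}
Let \(v\in\cN(\Omega)\) be regular.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If \(z_\eps=z_0+\eps v+o(\eps)\) in \(C^2(\overline\Omega)\), then \(z_\eps\) has no KIDs on \(\Omega\) for small \(\eps\ne0\).
\item If \(Q(v,v)=0\), then for every \(s>n/2+2\) there are \(z_\eps\in\cV(\Omega)\) with \(z_\eps=z_0+\eps v+O(\eps^2)\) in \(X^s\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise, Lemma~\ref{lem:kid} gives \(\eps_j\to0\), \(\eps_j\ne0\), and KIDs \(\xi_j\) of \(z_{\eps_j}\) that converge to a nonzero \(\xi\in\cK\).
For \(w\in\cN(\Omega)\) we have
\[
\int_\Omega\langle\xi_j,D\Phi(z_{\eps_j})w\rangle\,dV_{g_{\eps_j}}=0,\qquad
D\Phi(z_{\eps_j})w=\eps_jD^2\Phi(z_0)(v,w)+o(\eps_j).
\]
Dividing by \(\eps_j\) and passing to the limit gives \(Q(v,w)(\xi)=0\) for all \(w\).
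This contradicts regularity.

(ii) Choose \(w_1,\dots,w_d\in\cN(\Omega)\) such that the \(Q(v,w_i)\) form a basis of \(\cK^*\), and put \(v_b=v+\sum_ib_iw_i\).
For \(u\in E^s_\perp\) and \(b\in\R^d\), set
\[
\Psi(\eps,u,b)=\eps^{-2}\,\Phi\bigl(z_0+\eps v_b+\eps^2Su\bigr)\in E^s .
\]
Since \(\Phi(z_0)=0\) and \(Pv_b=0\), Taylor's formula extends \(\Psi\) smoothly to \(\eps=0\), with
\[
\Psi(0,u,b)=u+\tfrac12D^2\Phi(z_0)(v_b,v_b).
\]
The condition \(Q(v,v)=0\) says that \(u_0=-\frac12D^2\Phi(z_0)(v,v)\) lies in \(E^s_\perp\).
We have \(\Psi(0,u_0,0)=0\), and the derivative in \((u,b)\) at this point is
\[
(\dot u,\dot b)\longmapsto\dot u+\sum_i\dot b_i\,D^2\Phi(z_0)(v,w_i).
\]
By the choice of the \(w_i\), this is an isomorphism from \(E^s_\perp\times\R^d\) onto \(E^s\).
The implicit function theorem gives zeros \((\eps,u(\eps),b(\eps))\) of \(\Psi\) with \(b(\eps)=O(\eps)\).
The corresponding data are vacuum, and they are smooth by Lemma~\ref{lem:regularity}.
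\end{proof}

Let \(\cV^*(\Omega)\subset\cV(\Omega)\) consist of the data with no KIDs on \(\Omega\).
It is open by Lemma~\ref{lem:kid}.

\begin{proposition}\label{prop:removal}
The data with no local KIDs in \(\Omega\) form a dense \(G_\delta\) subset of \(\cV^*(\Omega)\).
If some \(v_0\in\cN(\Omega)\) satisfies \eqref{eq:hypothesis}, then \(z_0\) lies in the closure of \(\cV^*(\Omega)\).
\end{proposition}

\begin{proof}
The second assertion follows from Lemmas~\ref{lem:regular-zero} and~\ref{lem:curve}, since \(s\) can be taken arbitrarily large.

For the first, fix a countable basis of coordinate balls \(B\Subset\Omega\).
For each \(B\), the set of data in \(\cV^*(\Omega)\) with no KIDs on \(B\) is open by Lemma~\ref{lem:kid}.
We show that it is dense.
Take any \(z_1\in\cV^*(\Omega)\) as the background.
Lemma~\ref{lem:regular-zero}, applied on \(B\), gives \(v\in\cN(B)\) that is regular for \(B\).
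This \(v\) also lies in \(\cN(\Omega)\), and \(z_1\) has no KIDs on \(\Omega\).
So Lemma~\ref{lem:curve}(ii), applied on \(\Omega\), gives a curve in \(\cV(\Omega)\) through \(z_1\) tangent to \(v\).
By Lemma~\ref{lem:curve}(i), applied on \(B\), its points with small \(\eps\ne0\) have no KIDs on \(B\).
Baire's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
There is no nonzero future causal KID, so \eqref{eq:hypothesis} holds with \(v_0=0\).
Apply Proposition~\ref{prop:removal}.
\end{proof}

\section{Closed manifolds}\label{sec:closed}

It remains to treat closed data that do have a future causal KID.
We show that such data lie in a Ricci-flat product spacetime.
There a uniform expansion supplies the element \(v_0\) of \eqref{eq:hypothesis}, as it does for the flat torus in \cite{BrillDeser}.

We use Galloway's form of the Lorentzian splitting theorem \cite{Galloway}.
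It applies to a connected globally hyperbolic spacetime with nonnegative Ricci curvature in timelike directions.
If this spacetime contains a complete timelike geodesic that maximizes length between any two of its points, then it is isometric to \((\R\times\Sigma,-dT^2+\sigma)\), with \((\Sigma,\sigma)\) complete.
For a related splitting result in the presence of a timelike conformal Killing field, see \cite{CFH}.

\begin{proposition}\label{prop:split}
Let \(z_0\) be vacuum data on a closed connected manifold \(M\) with a nonzero future causal KID.
Then \(\Lambda=0\), and \(z_0\) is induced on a spacelike graph in \((\R\times\Sigma,-dT^2+\sigma)\), where \((\Sigma,\sigma)\) is closed and Ricci-flat.
\end{proposition}

\begin{proof}
Let \((N,Y)\) be the KID.
If \(N(p)=0\), then \(|Y|\le N=O(\operatorname{dist}(p,\cdot)^2)\), so the one-jet of the KID vanishes at \(p\).
Lemma~\ref{lem:kid} excludes this, and hence \(N_0=\min N>0\).
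Differentiating \(\Phi(c^2g,cK)\) at \(c=1\) gives \(P(2g,K)=(-4\Lambda,0)\).
Pairing with the KID yields \(\Lambda\int_MN\,dV_g=0\), so \(\Lambda=0\).

Consider on \(\R\times M\) the Killing development
\[
\gamma=-N^2dt^2+g_{ij}(dx^i+Y^idt)(dx^j+Y^jdt).
\]
Every slice \(\{t=\mathrm{const}\}\) carries the data \(z_0\).
The KID equations are the evolution equations for these time-independent data, so \(\gamma\) is Ricci-flat \cite{BC}.
Along a causal curve, \(|dx/dt|_g\) is uniformly bounded.
Thus the slices are Cauchy surfaces, and \(\gamma\) is globally hyperbolic.

Fix \(L>0\).
An integral curve of the unit normal \(N^{-1}(\partial_t-Y)\) from \(t=-L\) to \(t=L\) has length at least \(2N_0L\).
Its endpoints are therefore joined by a maximizing unit-speed timelike geodesic \(c_L\colon[0,\ell]\to\R\times M\) with \(\ell\ge2N_0L\).
The function \(\theta=t\circ c_L\) is increasing, and \(\int_0^\ell\theta'=2L\).
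Put \(C=7/N_0\).
By the weak-type inequality on the line, the uncentered maximal function of \(\theta'\) exceeds \(C\) on a set of measure at most \(4L/C<\ell/3\).
So there is \(r_0\in[\ell/3,2\ell/3]\) with
\[
|\theta(r)-\theta(r_0)|\le C|r-r_0|\qquad\text{for all }r\in[0,\ell].
\]
Shift the parameter by \(r_0\), and translate \(c_L\) by the isometry \(t\mapsto t-\theta(r_0)\).
We obtain maximizing geodesics, defined at least on \([-\ell/3,\ell/3]\), with \(|t(c_L(r))|\le C|r|\).

The initial velocities are unit future timelike vectors over \(\{t=0\}\) with \(dt\le C\), so they lie in a compact set.
Along a sequence \(L\to\infty\) they converge to the initial velocity of an inextendible timelike geodesic \(c\).
On its maximal interval, \(c\) satisfies \(|t(c(r))|\le C|r|\).
It also meets every Cauchy surface \(\{t=\mathrm{const}\}\), so this interval is \(\R\).
The Lorentzian distance is continuous in a globally hyperbolic spacetime, so \(c\) maximizes between any two of its points.

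The splitting theorem now applies, and \(\sigma\) is Ricci-flat because \(\gamma\) is.
Each line \(\R\times\{y\}\) meets the Cauchy surface \(\{t=0\}\) exactly once and transversally.
Hence \(M\) is a graph over \(\Sigma\), and \(\Sigma\) is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By Proposition~\ref{prop:removal} with \(\Omega=M\), it suffices to find, for each \(z_0\in\cV(M)\), an element \(v_0\in\cN(M)\) satisfying \eqref{eq:hypothesis}.
If there is no nonzero future causal KID, take \(v_0=0\).

Otherwise, realize \(M\) as the graph in Proposition~\ref{prop:split}, with \(\partial_T\) future directed.
For small \(\eps\), let \(z(\eps)\) be the data induced on this graph by
\[
\gamma_\eps=-dT^2+(1+\eps T)^2\sigma .
\]
Since \(\sigma\) is Ricci-flat, the Einstein tensor of \(\gamma_\eps\) is
\[
\eps^2G_2+O(\eps^3),\qquad
G_2=\frac{n-1}{2}\bigl(n\,dT^2-(n-2)\sigma\bigr).
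\]
By \eqref{eq:gauss}, \(\Phi(z(\eps))=O(\eps^2)\), so \(v_0=z'(0)\) lies in \(\cN(M)\).
The coefficient of \(\eps^2\) in \(\Phi(z(\eps))\) is \(\frac12Pz''(0)+\frac12D^2\Phi(z_0)(v_0,v_0)\).
Its first term is annihilated by every KID \(\xi=(N,Y)\).
Thus
\[
Q(v_0,v_0)(\xi)=2\int_MG_2(\nu,N\nu+Y)\,dV_g .
\]
For future causal vectors \(U_1,U_2\) we have \(|\sigma(U_1,U_2)|\le dT(U_1)\,dT(U_2)\).
Consequently \(G_2(U_1,U_2)\ge(n-1)\,dT(U_1)\,dT(U_2)\).
The integral is therefore positive when \(\xi\) is nonzero and future causal, which is \eqref{eq:hypothesis}.
\end{proof}

\section{Developments, prescription and gluing}\label{sec:applications}

We first transfer Theorem~\ref{thm:closed} from the initial surface to the whole spacetime.
We use Cauchy stability in the following form; see \cite[Chapter~15]{Ringstrom}.
Let \(\Sigma\) be a closed spacelike Cauchy surface of a vacuum spacetime with metric \(\gamma\).
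Let \(\mathcal W\) be a compact region between two such surfaces, with \(\Sigma\) in its interior.
Suppose that vacuum data on \(\Sigma\) converge smoothly to the induced data.
Then \(\mathcal W\) eventually embeds in their maximal globally hyperbolic developments, with \(\Sigma\) fixed, so that the metrics converge to \(\gamma\) in \(C^\infty(\mathcal W)\).
Any given spacelike Cauchy surface of \(\gamma\) in \(\mathcal W\) is eventually a Cauchy surface of these developments.

\begin{corollary}\label{cor:spacetime}
Let \(M\) be closed and connected, with \(n\ge3\).
For a residual set of \(z\in\cV(M)\), no open subset of the maximal globally hyperbolic development of \(z\) carries a nonzero Killing field.
\end{corollary}

\begin{proof}
Let \(\exp_z\) be the normal exponential map of \(M\) in the development of \(z\), defined on an open subset of \(\R\times M\).
It is surjective, since every point off a compact Cauchy surface is joined to it by a maximizing normal geodesic.

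Let \(B\) range over a countable basis of coordinate balls in \(\R\times M\).
Let \(\mathcal O_B\) be the set of \(z\) for which \(\exp_z\) is defined on \(\overline B\) and embeds it.
By Cauchy stability, \(\mathcal O_B\) is open, and the pulled-back metric on \(\overline B\) depends continuously on \(z\in\mathcal O_B\).
Let \(\mathcal Z_B\subset\mathcal O_B\) be the set where this metric has a nonzero Killing field on \(B\).
It is closed in \(\mathcal O_B\), by the argument of Lemma~\ref{lem:kid} applied to the Killing equation.
By Sard's theorem, every \(z\) whose development has a nonzero local Killing field lies in some \(\mathcal Z_B\).
It therefore suffices to show that \(\mathcal Z_B\) has empty interior.

Let \(z\in\mathcal Z_B\) and \(p\in\exp_z(B)\).
There is a smooth spacelike Cauchy surface \(\Sigma\) through \(p\) \cite{BS}.
By Theorem~\ref{thm:closed}, the data on \(\Sigma\) are a limit of vacuum data with no local KIDs.
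By Cauchy stability, the developments of these data induce data \(z_j\to z\) on \(M\), and \(p\in\exp_{z_j}(B)\) for large \(j\).
A Killing field near \(p\) restricts to a KID on an open subset of \(\Sigma\), so it vanishes there.
A Killing field that vanishes on a piece of a spacelike hypersurface is zero.
Hence \(z_j\notin\mathcal Z_B\) for large \(j\).
\end{proof}

Call a domain \emph{admissible} for \(z_0\) if it is a closed manifold, or if it carries no nonzero future causal KID.
The next corollary is the counterpart of \cite[Proposition~4.3]{TZ} for the full constraint map, with no symmetry assumed.

\begin{corollary}\label{cor:open}
Let \(\Omega\) be admissible for the vacuum data \(z_0\), and let \(\mathcal U\) be a \(C^\infty\) neighborhood of \(z_0\).
There exist \(s\) and \(\delta>0\) with the following property.
Every smooth pair \((f,\alpha)\) supported in \(\overline\Omega\) with \(\|(f,\alpha)\|_{H^s}<\delta\) equals \(\Phi(z)\) for some \(z\in\mathcal U\) that agrees with \(z_0\) outside \(\Omega\).
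\end{corollary}

\begin{proof}
Theorem~\ref{thm:closed} or~\ref{thm:local} gives \(z_1\in\cV^*(\Omega)\) in the interior of \(\mathcal U\).
Choose \(s>n/2+2\) so that \(\mathcal U\) contains \(z_1+v\) for all smooth \(v\) that are small in \(X^s\).
Let \(S\) be the operator of Lemma~\ref{lem:inverse} for \(z_1\); it is defined on all of \(E^s\).
The map \(u\mapsto\Phi(z_1+Su)\) vanishes at \(0\), and its derivative there is the identity.
The inverse function theorem and Lemma~\ref{lem:regularity} give the result.
\end{proof}

When \(z_0\) has KIDs, the solution cannot in general be chosen to depend differentiably on \((f,\alpha)\) and to equal \(z_0\) at \((f,\alpha)=0\).
Its derivative would be a right inverse of \(P\).

Finally, we recall the gluing theorem of Chru\'sciel, Isenberg and Pollack \cite[Theorem~1.1]{CIP}.
Let \(z_0\) be vacuum data on a possibly disconnected manifold \(M\), let \(\Omega_1,\Omega_2\) be disjoint domains with no KIDs, and let \(p_i\in\Omega_i\).
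Let \(M^\#\) be obtained from \(M\) by deleting small balls about \(p_1,p_2\) and joining the two boundary spheres by a neck.
For all \(\eps>0\) and \(m\in\mathbb N\), there are vacuum data on \(M^\#\) that equal \(z_0\) outside \(\Omega_1\cup\Omega_2\) and are \(\eps\)-close to \(z_0\) in \(C^m\) outside the \(\eps\)-balls about \(p_1,p_2\).

\begin{corollary}\label{cor:glue}
The same conclusion holds whenever \(\Omega_1\) and \(\Omega_2\) are admissible.
In particular, any two vacuum data sets on closed manifolds, with the same \(n\ge3\) and the same \(\Lambda\), can be joined in this way at any pair of points.
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:closed} and~\ref{thm:local}, an arbitrarily small vacuum deformation supported in \(\overline{\Omega}_1\cup\overline{\Omega}_2\) removes all local KIDs in \(\Omega_1\cup\Omega_2\).
Apply the gluing theorem to the deformed data, on small balls about \(p_1\) and \(p_2\).
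\end{proof}

\end{document}
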